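\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\Eq}{\mathrm{Eq}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{The optimal size of almost equilateral sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $n$-dimensional normed spaces in which every $(1+\eps)$-equilateral set has at most $\exp(n^{1/2+\delta})$ points, where $\delta\to0$ as $\eps\to0$. This gives a negative answer to a question of Ostrovskii and Randrianantoanina. The exponent $1/2$ is optimal: every $n$-dimensional normed space contains such a set with $\exp(n^{1/2-o(1)})$ points.
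\end{abstract}

\section{Introduction}

A basic feature of high dimensional Euclidean space is that independent random points on its sphere are all at almost the same distance from each other, even when there are exponentially many of them. It is natural to ask how much of this survives in an arbitrary normed space.

\begin{Definition}
A subset $S$ of a normed space $X$ is \emph{$(1+\eps)$-equilateral} if there is $r>0$ such that $r\leq\|x-y\|\leq(1+\eps)r$ for all distinct $x,y\in S$. Denote by $\Eq(X,\eps)$ the largest cardinality of such a set, and by $\Eq(n,\eps)$ the minimum of $\Eq(X,\eps)$ over all real normed spaces of dimension $n$.
\end{Definition}

A volumetric argument shows that $\Eq(X,\eps)\leq(3+2\eps)^n$, and an exponential lower bound is known in several situations. If $1+\eps>\sqrt2$, it holds in \emph{every} $n$-dimensional space, by the theorem of Arias-de-Reyna, Ball and Villa \cite{ABV} on the concentration of distances. For arbitrarily small $\eps$ it holds in spaces with a $1$-subsymmetric basis, as was shown by Bastero, Bernu\'es and Kalton \cite{BBK}. For small $\eps$ and without assumptions on $X$, the standard argument goes through the Dvoretzky-Milman Theorem \cite{Milman}: one places the points in an almost Euclidean section of dimension $c(\eps)\log n$, which leads only to $\Eq(n,\eps)\geq n^{c'(\eps)}$. The case $\eps=0$ is the subject of Petty's conjecture, and we refer to \cite{SV} for it.

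Ostrovskii and Randrianantoanina \cite[Problem 2.5]{OR} asked whether the exponential bound always holds: is it true that for every $\eps>0$,
\[
\Eq(n,\eps)\geq\exp(c(\eps)n)\,?
\]
Our main result is that this fails by a power of $n$ in the exponent.

\begin{tcolorbox}
\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $0<\delta<1$ and $\eps\leq2^{-C/\delta^2}$. For every $n\geq n_0(\delta)$ there is an $n$-dimensional normed space $X$ for which
\[
\Eq(X,\eps)\leq\exp\big(n^{1/2+\delta}\big).
\]
\end{Theorem}
\end{tcolorbox}

We complement it with a much simpler estimate, showing that $1/2$ is the right exponent.

\begin{Theorem}\label{thm:lower}
Let $0<\eps,\delta<1$. If $n\geq n_1(\eps,\delta)$, then every $n$-dimensional normed space $X$ satisfies $\Eq(X,\eps)\geq\exp(n^{1/2-\delta})$.
\end{Theorem}

\begin{Remark}
The two theorems imply that
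\[
\lim_{\eps\to0}\liminf_{n\to\infty}\frac{\log\log\Eq(n,\eps)}{\log n}
=\lim_{\eps\to0}\limsup_{n\to\infty}\frac{\log\log\Eq(n,\eps)}{\log n}=\frac12 .
\]
For a fixed small $\eps$ they place the exponent between $1/2$ and $1/2+C'/\sqrt{\log(1/\eps)}$. We do not know if it equals $1/2$ for some fixed $\eps$.
\end{Remark}

Let us describe the construction informally. It starts from a random $n$-dimensional subspace of $\ell_\infty^N$, where $\log N\approx\sqrt n$; random spaces of this type go back to Figiel and Johnson \cite{FJ}. That space is not a counterexample. One can prescribe about $\sqrt n$ coordinates of a vector to be $1$ while keeping the others small, and choosing the positions of these `spikes' at random produces exponentially many almost equidistant points.

To destroy such configurations, we make a vector slightly longer if its spikes contain a large star of a sparse random hypergraph. In a large set of points, \emph{some} difference $x-y$ must contain a star by accident. Therefore, if the set is almost equilateral, \emph{every} difference has to earn the same bonus, and the stars must have been planted in the points themselves. We then view the centres of the planted stars as spikes of a higher level, give a larger bonus to stars made of those, and repeat.

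\begin{tcolorbox}
A large almost equilateral set that uses spikes of one level contains a pair of points that earns the bonus of the next level, and that pair is too far apart. On the other hand, the number of spikes that a vector can have drops by a power of $n$ from one level to the next, so the last level is out of reach.
\end{tcolorbox}

\begin{Remark}
Two devices in the proof are borrowed from combinatorics. Fixing popular coordinates until the remaining ones are spread out is familiar from work on sunflowers \cite{ALWZ}. Building a pair of points by alternately restricting two large sets resembles the simulation argument of Raz and McKenzie \cite{RM}. No result from these articles is used.
\end{Remark}

Theorem \ref{thm:main} is proved in Sections \ref{sec:prelim}--\ref{sec:pair}, and Theorem \ref{thm:lower} in Section \ref{sec:lower}.

\section{Preliminaries and a reduction step}\label{sec:prelim}

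We write $\|\cdot\|_2$ for the Euclidean norm, $|A|$ for the cardinality of $A$, and $[N]=\{1,\dots,N\}$. Logarithms are natural. For the standard facts on gaussian measures that are used below, see \cite{AGM,Ledoux}.

\subsection{Preliminaries}

Until the end of Section \ref{sec:pair}, fix $0<\delta<1/2$ and assume that $n$ is sufficiently large in terms of $\delta$. Define the constants
\[
D=\lceil6/\delta\rceil,\qquad\Lambda=2^{D+9},\qquad\eps=\Lambda^{-2D},\qquad
\gamma_i=\eps(\Lambda^i-1),\qquad\beta_i=\eps\Lambda^{i+1}/8,
\]
and the parameters
\[
s=\sqrt n,\qquad N=\lfloor e^s\rfloor,\qquad k=\lceil s\rceil,\qquad
T=n^{1/2+\delta},\qquad\tau=T\log^2n,\qquad p=n^{-700}.
\]
We will construct a space $X$ with $\Eq(X,\eps)<\exp(11\tau/\eps^2)$. Theorem \ref{thm:main} follows by using this with $\delta/2$ in place of $\delta$.

Let $g_1,\dots,g_N$ be independent standard gaussian vectors in $\R^n$, and for $x\in\R^n$ write
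\[
x(a)=\inr{g_a,x},\qquad a\in[N].
\]
Let $\mathcal Q$ be the set of powers of $2$ in $[30\log n,s]$. For $q\in\mathcal Q$, let $H_q$ be the random $3$-uniform hypergraph on $[N]$ that contains each triple independently with probability $e^{-q}$, and put
\[
j_q=\lceil T/q\rceil,\qquad L_q=\lceil e^{2q}\rceil .
\]
By an \emph{edge} we mean an edge of one of these hypergraphs.

\begin{Lemma}\label{lem:random}
With probability $1-o(1)$, the following hold.
\begin{enumerate}
\item[(G1)] For every $x\in\R^n$, $\max_a|x(a)|\geq\sqrt s\,\|x\|_2$.
\item[(G2)] For any $k$ distinct indices and any signs, $\|\pm g_{a_1}\pm\dots\pm g_{a_k}\|_2\leq3k\sqrt s$.
\item[(G3)] Among any $\lceil N/n^2\rceil$ points that satisfy $|x(a)-y(a)|\leq1.01$ for every pair $x,y$ and every $a$, there are two at Euclidean distance at most $0.52/\sqrt s$.
\item[(G4)] If $x_1,\dots,x_{n^4}$ (not necessarily distinct) have mutual Euclidean distances at most $0.55/\sqrt s$, then at most $n^5$ indices $a$ satisfy $\max_{l,l'}|x_l(a)-x_{l'}(a)|\geq0.9$.
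\item[(H1)] For $q\in\mathcal Q$, every $V\subset[N]$ with $|V|\leq n^5$ contains at most $4|V|s/q$ edges of $H_q$.
\item[(H2)] Let $q\in\mathcal Q$ and $L=L_q$. Let $u,a_1,\dots,a_L,b_1,\dots,b_L\in[N]$ be distinct, and let $Y_l,Y'_l\subset[N]$, $1\leq l\leq L$, have cardinality at most $n$. If $Y_l\cap Y'_{l'}=\emptyset$ for at least $L^2/2$ pairs $(l,l')$, then $\{u,a_l,b_{l'}\}\in H_q$ for one of these pairs.
\end{enumerate}
\end{Lemma}

\begin{proof}
With probability $1-o(1)$, $\max_a\|g_a\|_2\leq2\sqrt n$. Let $\mathcal N$ be a $1/n$-net of the Euclidean unit ball with $|\mathcal N|\leq(3n)^n$. Replacing a point by its neighbour in $\mathcal N$ changes each $x(a)$ by $o(1)$ and changes Euclidean distances by $o(1/\sqrt s)$.

(G1) If $\|x\|_2\geq0.99$, then $\PP(|x(a)|\geq1.1\sqrt s)\geq e^{-0.7s}$. This fails for all $a$ with probability at most $\exp(-Ne^{-0.7s})$, and we take the union bound over $\mathcal N$.

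(G2) Each signed sum is distributed as $\sqrt k\,g_1$. Since $n\leq ks$, its norm exceeds $3k\sqrt s$ with probability at most $e^{-2ks}$. There are at most $(2N)^k$ sums.

(G3) By (G1), a counterexample has Euclidean diameter at most $1.01/\sqrt s$, and we may translate it into the unit ball. Thus, consider $\lceil N/n^2\rceil$ points of $\mathcal N$ with mutual distances in $[0.515/\sqrt s,1.1/\sqrt s]$. By the Sudakov-Fernique inequality (comparing with independent gaussian variables),
\[
\E\max_x x(a)\geq(1-o(1))\frac{0.515}{\sqrt{2s}}\sqrt{2\log(N/n^2)}=0.515-o(1).
\]
Hence $\max_{x,y}(x(a)-y(a))$ has mean at least $1.03-o(1)$. It is a $1.1/\sqrt s$-Lipschitz function of $g_a$, so it exceeds $1.02$ with probability at least $1/2$. The probability that this happens for no $a$ is at most $2^{-N}$, while the number of configurations is $\exp(o(N))$.

(G4) Again we may translate the points into the unit ball. Consider $n^4$ points of $\mathcal N$ with mutual distances at most $0.56/\sqrt s$. For a fixed $a$, two of them differ by at least $0.89$ at $a$ with probability at most $n^8\exp(-0.89^2s/(2\cdot0.56^2))\leq e^{-1.2s}$. The probability that there are $n^5$ such indices is at most $(Ne^{-1.2s})^{n^5}\leq e^{-0.2sn^5}$, and there are at most $(3n)^{n^5}$ configurations.

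(H1) Since $|V|^3\leq e^{q/2}$, the set $V$ contains at least $m$ edges of $H_q$ with probability at most $(|V|^3e^{-q})^m\leq e^{-qm/2}$. For $m>4|V|s/q$ this is at most $N^{-2|V|}$, and we sum over $V$ and $q$.

(H2) There are at most $\exp(5Lns)$ choices of the indices and the sets. For each one, the failure probability is at most $\exp(-e^{-q}L^2/2)\leq\exp(-Ln^{30}/2)$.
\end{proof}

Fix a realization for which Lemma \ref{lem:random} holds. A \emph{star} centred at $u$ consists of some $q\in\mathcal Q$ and edges $\{u,a_l,b_l\}\in H_q$, $1\leq l\leq j_q$, where the $2j_q$ indices $a_l,b_l$ are distinct.

Define finite sets $\M_u^i$ of probability measures on $[N]$ as follows. The only element of $\M^0_u$ is the point mass at $u$. For $i\geq1$, $\M_u^i$ consists of all the measures
\begin{equation}\label{eq:measures}
\mu=\frac12\mu_u+\frac1{4j_q}\sum_{l=1}^{j_q}(\mu_{a_l}+\mu_{b_l}),
\end{equation}
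where $\{u,a_l,b_l\}$ is a star centred at $u$, and $\mu_a\in\M_a^{i-1}$ for each index $a$ of the star. Note that $\mu(\{u\})\geq2^{-i}$ for $\mu\in\M_u^i$.

\begin{tcolorbox}
The space $X$ is $\R^n$ with the norm
\[
\|x\|=\max_{0\leq i\leq D}\ \max_{u\in[N]}\ \max_{\mu\in\M_u^i}\ (1+\gamma_i)\int|x(a)|\,d\mu(a).
\]
\end{tcolorbox}

Since $\gamma_0=0$, we have $\|x\|\geq\max_a|x(a)|\geq\sqrt s\|x\|_2$, so this is indeed a norm. The measures have two properties that we need.

\begin{Lemma}\label{lem:measures}
Let $V\subset[N]$, $0\leq i\leq D$ and $\mu\in\M_u^i$.
\begin{enumerate}
\item[(1)] If $|V|\leq n^5$ and $\mu(V^c)<8^{-D}$, then $u\in V$ and $i<D$.
\item[(2)] Let $V$ be the disjoint union of $V_1$ and $V_2$, and assume that no edge contained in $V$ meets both. If $u\in V_1$, then $\mu(V_2)\leq2^i\mu(V^c)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Put $V^{(0)}=V$. Let $V^{(i)}$ be the set of $u\in V^{(i-1)}$ that, for some $q$, belong to at least $j_q/2$ edges of $H_q$ contained in $V^{(i-1)}$. By (H1),
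\[
|V^{(i)}|\leq\sum_{q\in\mathcal Q}\frac{12|V^{(i-1)}|s/q}{j_q/2}\leq24|\mathcal Q|\,n^{-\delta}\,|V^{(i-1)}|.
\]
As $|\mathcal Q|\leq\log n$ and $D\delta\geq6$, the set $V^{(D)}$ is empty.

It suffices to show that $\mu\in\M^i_u$ and $\mu(V^c)<8^{-i}$ imply that $u\in V^{(i)}$. This is clear for $i=0$. For $\mu$ as in \eqref{eq:measures}, we have $\mu_u(V^c)<8^{-(i-1)}$, and by Markov's inequality fewer than a quarter of the $2j_q$ indices $a_l,b_l$ satisfy $\mu_a(V^c)\geq8^{-(i-1)}$. By induction, at least half of the edges of the star are contained in $V^{(i-1)}$.

(2) The case $i=0$ is trivial. In \eqref{eq:measures}, the induction hypothesis applies to $\mu_u$. If $a_l,b_l\in V$, then both are in $V_1$, and it applies to $\mu_{a_l}$ and $\mu_{b_l}$ as well. Otherwise $(\mu_{a_l}+\mu_{b_l})(V^c)\geq2^{-(i-1)}$, and therefore
\[
(\mu_{a_l}+\mu_{b_l})(V_2)\leq2\leq2^i(\mu_{a_l}+\mu_{b_l})(V^c).\qedhere
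\]
\end{proof}

\subsection{A reduction step}

Assume, towards a contradiction, that $S\subset X$ has all its distances in $[1,1+\eps]$ and that $|S|\geq\exp(11\tau/\eps^2)$. We first pass to a more regular subset.

Set $\rho=\eps/(3\sqrt s)$. Let $w$ and $r$ be the centre and the radius of the smallest Euclidean ball containing $S$; thus $r\leq1.01/\sqrt s$. If $v$ is a Euclidean unit vector and the half-space $\{x:\inr{x-w,v}\geq\rho\}$ contains at least $e^{-\tau}|S|$ points of $S$, replace $S$ by these points. They lie in the ball of radius $\sqrt{r^2-\rho^2}$ around $w+\rho v$, so this can be repeated at most $10/\eps^2$ times.

Translate the final centre to $0$. It belongs to the convex hull of the final set, which we still call $S$. Therefore $|S|\geq e^\tau$, every $x\in S$ satisfies
\[
\|x\|_2\leq1.01/\sqrt s,\qquad\max_a|x(a)|\leq1+\eps,
\]
and for every Euclidean unit vector $v$,
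\begin{equation}\label{eq:regular}
|\{x\in S:\inr{x,v}\geq\rho\}|<e^{-\tau}|S|.
\end{equation}

\begin{Definition}
A set $A\subset S$ is \emph{large} if $|A|\geq e^{-\tau/3}|S|$. A point $x$ \emph{vanishes} at $a$ if $|x(a)|\leq\eps$. An index $a$ is \emph{pinned} on $A$ if the values $x(a)$, $x\in A$, lie in an interval of length $\eps$ that is disjoint from $[-\eps,\eps]$.

A pair $(A,P)$ is \emph{pure} if every $a\in P$ is pinned on $A$, and for every $a\notin P$ at most $p|A|$ points of $A$ do not vanish at $a$.
\end{Definition}

Put $\kappa=p\eps/4$, and note that $\kappa^k\geq e^{-T}$.

\begin{Lemma}\label{lem:pure}
Let $A$ be large and let every index in $P$ be pinned on $A$. There is a pure pair $(A',P')$ with $A'\subset A$, $P'\supset P$, $|P'|<k$ and $|A'|\geq\kappa^{|P'\setminus P|}|A|$.
\end{Lemma}

\begin{proof}
If purity fails at some $a\notin P$, then $a$ is pinned on a subset of proportion at least $\kappa$, because $[-1-\eps,1+\eps]\setminus[-\eps,\eps]$ is a union of at most $4/\eps$ intervals of length $\eps$. Pass to that subset, add $a$ to $P$, and repeat.

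If at some stage there were $k$ pinned indices, then for a suitable signed sum $v$ of the corresponding vectors $g_a$, at least $e^{-T}|A|\geq e^{-\tau}|S|$ points would satisfy $\inr{x,v}>k\eps$. By (G2), this contradicts \eqref{eq:regular}.
\end{proof}

\begin{Definition}
Let $0\leq i<D$ and $Z\subset[N]$. An index $u$ is an \emph{$(i,Z)$-spike} of $x$ if there is $\mu\in\M_u^i$ such that
\[
\int_{Z^c}|x(a)|\,d\mu(a)\geq1-\beta_i .
\]
For $A\subset S$, let $\Sigma_i(A,Z)$ be the set of all $(i,Z)$-spikes of points of $A$.
\end{Definition}

Observe that $\Sigma_i(A,Z)$ can only shrink when $A$ shrinks or $Z$ grows. The proof of Theorem \ref{thm:main} consists of the following two claims.
\begin{enumerate}
\item[(1)] \underline{Spikes cannot be avoided:} for every large $A$ and every $Z\subset[N]$ with $|Z|\leq n^{600}$,
\begin{equation}\label{eq:spikes}
\bigcup_{i<D}\Sigma_i(A,Z)\not\subset Z.
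\end{equation}
\item[(2)] \underline{Some pair reaches the next level:} there are $i<D$, $x,y\in S$, $u\in[N]$ and $\mu\in\M_u^{i+1}$ for which
\begin{equation}\label{eq:pair}
\int|x(a)-y(a)|\,d\mu(a)\geq1-\beta_i-2\eps.
\end{equation}
\end{enumerate}
The first is proved in Section \ref{sec:spikes}, and is used in Section \ref{sec:pair} to prove the second.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming \eqref{eq:pair}]
We have $\gamma_{i+1}=8\beta_i-\eps$ and $64\eps\leq\beta_i\leq1/8$. Hence
\[
\|x-y\|\geq(1+8\beta_i-\eps)(1-\beta_i-2\eps)\geq1+6\beta_i-5\eps>1+\eps,
\]
which is a contradiction.
\end{proof}

\section{Spikes cannot be avoided---proof of \eqref{eq:spikes}}\label{sec:spikes}

The idea is to find two points whose difference is large only where exactly one of them is large, and for which no edge links the two kinds of coordinates. The norm of their difference is then due to just one of the points. We begin by showing that typical points are close enough for (G4) to apply.

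\begin{Lemma}\label{lem:close}
Let $A\subset S$ satisfy $|A|\geq e^{-\tau/2}|S|$, and let $x,y$ be independent and uniform in $A$. With probability at least $1-e^{-T}$, $0<\|x-y\|_2\leq0.55/\sqrt s$.
\end{Lemma}

\begin{proof}
By \eqref{eq:regular}, for every $x\in S$ all but $2e^{-\tau}|S|$ points $y\in S$ satisfy
\begin{equation}\label{eq:orth}
|\inr{x,y}|\leq\rho\|x\|_2\leq\eps/s.
\end{equation}
Let $S'$ be the set of $x\in S$ with $\|x\|_2>0.38/\sqrt s$. If $|S'|>2Ne^{-\tau}|S|$, one can greedily select $N$ points of $S'$ such that every two satisfy $|\inr{x,y}|\leq\eps/s$. Their mutual distances exceed $0.52/\sqrt s$, contradicting (G3).

Since $|A|\geq e^{\tau/2}$ and $\tau$ is much larger than $s+T$, it follows that with the stated probability $x$ and $y$ are distinct, lie outside $S'$, and satisfy \eqref{eq:orth}. In that case $\|x-y\|_2^2\leq(2\cdot0.38^2+2\eps)/s\leq0.55^2/s$.
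\end{proof}

\begin{Lemma}\label{lem:generic}
Let $A$ be large and $|Z|\leq n^{600}$. There are distinct $x,y\in A$ such that the set
\[
V=\{a:|x(a)-y(a)|\geq0.9\}
\]
has at most $n^5$ elements, is disjoint from $Z$, and is the disjoint union of sets $V_x,V_y$ with the following properties: $y$ vanishes on $V_x$, $x$ vanishes on $V_y$, and no edge contained in $V$ meets both $V_x$ and $V_y$.
\end{Lemma}

\begin{proof}
Let $(A',P)$ be a pure pair given by Lemma \ref{lem:pure}, with $A'\subset A$ and $|A'|\geq e^{-T}|A|$. Let $x_1,\dots,x_R$ be independent and uniform in $A'$, where $R=n^4$, and set
\[
V_{ll'}=\{a:|x_l(a)-x_{l'}(a)|\geq0.9\}.
\]
These sets are disjoint from $P$, because the indices in $P$ are pinned. We claim that with positive probability:
\begin{enumerate}
\item[(a)] the points are distinct and their mutual Euclidean distances are at most $0.55/\sqrt s$;
\item[(b)] all the points vanish on $Z\setminus P$;
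\item[(c)] $x_m$ vanishes on $V_{ll'}$ whenever $l,l',m$ are distinct.
\end{enumerate}
Indeed, (a) fails with probability $o(1)$ by Lemma \ref{lem:close}, and (b) fails with probability at most $R|Z|p=o(1)$. Next, condition on $x_l,x_{l'}$ that satisfy (a). By (G4), $|V_{ll'}|\leq n^5$, so $x_m$ fails to vanish on that set with probability at most $n^5p$. Finally, $R^3n^5p=o(1)$.

Fix a sample satisfying (a)--(c). All the sets $V_{ll'}$ are disjoint from $Z$. By (G4) their union $W$ has at most $n^5$ elements, and by (H1) it contains at most $n^6$ edges.

Call a pair $\{l,l'\}$ \emph{bad} if there is a set $e\subset V_{ll'}$, which is either a singleton or an edge, such that neither $x_l$ nor $x_{l'}$ vanishes on all of $e$. By (c), all the other points of the sample vanish on $e$, so $e$ determines the pair. Hence there are at most $n^5+n^6<\binom R2$ bad pairs.

Let $x,y$ be the points of a pair that is not bad. At every $a\in V$ exactly one of them vanishes, which defines $V_x$ and $V_y$. An edge in $V$ that met both sets would make the pair bad.
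\end{proof}

\begin{proof}[Proof of \eqref{eq:spikes}]
Take $x,y$ and $V$ as in Lemma \ref{lem:generic}, and put $z=x-y$. Since $\|z\|\geq1$, there are $0\leq i\leq D$ and $\mu\in\M_u^i$ with $\int|z(a)|\,d\mu\geq1-\gamma_i$. We have $|z(a)|\leq1+\eps$ everywhere and $|z(a)|<0.9$ outside $V$, and thus
\[
\mu(V^c)\leq10(\gamma_i+\eps)=10\eps\Lambda^i<8^{-D}.
\]
By Lemma \ref{lem:measures}, $i<D$ and $u\in V$, say $u\in V_x$; moreover, $\mu(V_y)\leq2^D\mu(V^c)$. As $y$ vanishes on $V_x$,
\begin{align*}
\int_{V_x}|x(a)|\,d\mu
&\geq1-\gamma_i-(1+\eps)\big(\mu(V_y)+\mu(V^c)\big)-\eps\\
&\geq1-\big(1+11(2^D+1)\big)\eps\Lambda^i\geq1-\beta_i .
\end{align*}
Since $V_x$ is disjoint from $Z$, the index $u$ is an $(i,Z)$-spike of $x$, and $u\notin Z$.
\end{proof}

\section{Reaching the next level---proof of \eqref{eq:pair}}\label{sec:pair}

\subsection{Highlights of the proof}

We have to find $x,y\in S$ whose spikes form a star, and which do not cancel each other's spikes.

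First, we pass to a subset of $S$ in which the number of available spikes is stable: it is at most $e^d$, and stays at least about $e^{d/2}$ in every subset that is not too small. Prescribing a spike then shrinks a set by a factor of about $e^{-d}$, and leaves enough choices to find an edge of $H_q$ for $q$ proportional to $d$. A star of $H_q$ has about $T/q$ edges, so the total loss is $e^{-O(T)}$ whatever the value of $d$.

Second, we build the star one edge at a time, by shrinking two sets $A$ and $B$ from which $x$ and $y$ will be selected. Cancellations are prevented by keeping both sets pure, with no new pinned index in common.

\subsection{A stable set of spikes}

For $i<D$, put $d_i(A,Z)=\log(2+|\Sigma_i(A,Z)|)\in[\log2,s+1]$. Start with $(A,Z)=(S,\emptyset)$. As long as there are $A'\subset A$ and $Z'\supset Z$ such that
\[
|A'|\geq e^{-20T}|A|,\qquad|Z'\setminus Z|\leq k,\qquad d_i(A',Z')<\tfrac12d_i(A,Z)\ \text{ for some }i,
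\]
replace $(A,Z)$ by $(A',Z')$. None of the $d_i$ ever increases, so the process stops after at most $2D\log n$ steps, at a pair $(A_*,Z_*)$ with
\[
|A_*|\geq e^{-\tau/4}|S|,\qquad|Z_*|\leq n.
\]
In particular, every subset of $A_*$ of proportion at least $e^{-20T}$ is large.

There is some $i<D$ for which $|\Sigma_i(A_*,Z_*)|\geq n^{500}$. Otherwise, the union of $Z_*$ and all these sets would be a set $Z$ that violates \eqref{eq:spikes} for $A=A_*$. Fix such an $i$, and put $d=d_i(A_*,Z_*)\geq500\log n$.

Let $q$ be the power of $2$ in $(d/16,d/8]$. Then $q\in\mathcal Q$, and we write $j=j_q$ and $L=L_q$. Note that
\begin{equation}\label{eq:budget}
(j+1)(d+2)\leq(T/q+2)(16q+2)\leq18T,\qquad1+2j+2L\leq e^{d/3}.
\end{equation}

By Lemma \ref{lem:pure}, there is a pure pair $(A_0,P_0)$ with $A_0\subset A_*$, $|P_0|<k$ and $|A_0|\geq\kappa^{|P_0|}|A_*|$. Set $Z=Z_*\cup P_0$. From here on, a \emph{spike} means an $(i,Z)$-spike.

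Call a pure pair $(A,P)$ \emph{$r$-admissible} if $A\subset A_0$, $P\supset P_0$, $|P|<k$, and
\[
|A|\geq(e^{-d}/4)^r\,\kappa^{|P|}\,|A_*| .
\]
Thus $(A_0,P_0)$ is $r$-admissible for every $r\geq0$. By \eqref{eq:budget}, if $r\leq j+1$ then every $r$-admissible pair satisfies $|A|\geq e^{-19T}|A_*|$.

\begin{Lemma}\label{lem:extend}
Let $(A,P)$ be $r$-admissible, where $r\leq j$. Let $Y\subset[N]\setminus P$ and $W\subset[N]$ satisfy $|Y|\leq n^2$ and $|W|\leq e^{d/3}$. There are $u\notin W$ and an $(r+1)$-admissible pair $(A',P')$ such that
\[
A'\subset A,\qquad P'\supset P,\qquad P'\cap Y=\emptyset,
\]
and $u$ is a spike of every point of $A'$.
\end{Lemma}

\begin{proof}
Let $A_1$ be the set of points of $A$ that vanish on $Y$. By purity, $|A_1|\geq|A|/2$.

Call $u\in\Sigma_i(A_1,Z)$ \emph{rare} if it is a spike of fewer than $e^{-d}|A_1|/2$ points of $A_1$. Since $|\Sigma_i(A_1,Z)|\leq e^d$, the set $A_2$ of points of $A_1$ that have no rare spike satisfies $|A_2|\geq|A_1|/2\geq e^{-20T}|A_*|$. By the choice of $(A_*,Z_*)$,
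\[
|\Sigma_i(A_2,Z)|\geq e^{d/2}-2>|W|.
\]
Hence there is a spike $u\notin W$ that is not rare.

At least $e^{-d}|A|/4$ points of $A_1$ have $u$ as a spike. They form a large set, on which every index in $P$ is pinned. Applying Lemma \ref{lem:pure} to it gives $(A',P')$. No index in $Y$ is pinned on $A'$, because all the points of $A'$ vanish there.
\end{proof}

\subsection{Proof of \eqref{eq:pair}}

\noindent\underline{\bf Step 1 --- building the star.}
We show by induction on $r=0,\dots,j$ that there are distinct indices $u,a_1,b_1,\dots,a_r,b_r$ and $(r+1)$-admissible pairs $(A,P_A)$ and $(B,P_B)$ with the following properties.

\begin{tcolorbox}
\begin{enumerate}
\item[(i)] $\{u,a_l,b_l\}\in H_q$ for every $l\leq r$.
\item[(ii)] The indices $u,a_1,\dots,a_r$ are spikes of every $x\in A$, and $b_1,\dots,b_r$ are spikes of every $y\in B$.
\item[(iii)] $P_A\cap P_B=P_0$.
\end{enumerate}
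\end{tcolorbox}

For $r=0$, apply Lemma \ref{lem:extend} to $(A_0,P_0)$ with $Y=W=\emptyset$ to obtain $u$ and $(A,P_A)$, and take $(B,P_B)=(A_0,P_0)$.

Assume that the claim holds for some $r<j$. We produce $L$ candidates on each side, and then select one from each using (H2). In every application of Lemma \ref{lem:extend}, let $W$ consist of the indices of the partial star and of all the candidates produced so far in this round. By \eqref{eq:budget}, $|W|\leq e^{d/3}$.

Apply Lemma \ref{lem:extend} $L$ times to $(A,P_A)$. Denote the outcome of the $l$-th application by $\tilde a_l$ and $(A^l,P_A\cup Y_l)$, where $Y_l\cap P_A=\emptyset$. In that application, let $Y$ be the union of $P_B\setminus P_0$ and the set of indices that belong to at least $L/(4k)$ of the sets $Y_1,\dots,Y_{l-1}$. Then $Y$ is disjoint from $P_A$, and $|Y|\leq k+4k^2\leq n^2$. As a result, each $Y_l$ is disjoint from $P_B$, and no index belongs to more than $L/(4k)+1$ of the sets $Y_1,\dots,Y_L$.

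Next, apply Lemma \ref{lem:extend} $L$ times to $(B,P_B)$ with $Y=P_A\setminus P_0$. Denote the outcomes by $\tilde b_l$ and $(B^l,P_B\cup Y'_l)$, where $Y'_l\cap P_B=\emptyset$. Each $Y'_l$ is disjoint from $P_A$. It has fewer than $k$ elements, so it meets at most $L/4+k\leq L/2$ of the sets $Y_1,\dots,Y_L$.

By (H2), there are $l,l'$ such that $Y_l\cap Y'_{l'}=\emptyset$ and $\{u,\tilde a_l,\tilde b_{l'}\}\in H_q$. Set $a_{r+1}=\tilde a_l$ and $b_{r+1}=\tilde b_{l'}$. The pairs $(A^l,P_A\cup Y_l)$ and $(B^{l'},P_B\cup Y'_{l'})$ are $(r+2)$-admissible and satisfy (i)--(iii).

\vspace{0.8em}
\noindent\underline{\bf Step 2 --- there are no cancellations.}
Consider the outcome for $r=j$, and let $x\in A$ and $y\in B$ be independent and uniform. For $v\in\{u,a_1,\dots,a_j\}$, choose $\mu_v\in\M_v^i$, depending only on $x$, such that
\[
\int_{Z^c}|x(a)|\,d\mu_v\geq1-\beta_i .
\]
Let $E$ be the set of $a\in Z^c$ at which neither $x$ nor $y$ vanishes. On $Z^c\setminus E$ we have $|x(a)-y(a)|\geq|x(a)|-\eps$.

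Let us bound $\E\mu_v(E)$. The set $P_B\setminus Z$ is disjoint from $P_A$ by (iii), so $x$ vanishes on all of it with probability at least $1-kp$. And if $a\notin P_B$, then conditionally on $x$, the point $y$ vanishes at $a$ with probability at least $1-p$. Thus $\E\mu_v(E)\leq(k+1)p$, and
\begin{equation}\label{eq:expect}
\E\int|x(a)-y(a)|\,d\mu_v\geq1-\beta_i-\eps-2(k+1)p\geq1-\beta_i-2\eps.
\end{equation}
Exchanging the roles of $x$ and $y$ gives measures $\mu_v\in\M^i_v$, $v\in\{b_1,\dots,b_j\}$, that depend only on $y$ and satisfy \eqref{eq:expect}.

Combining all these measures as in \eqref{eq:measures} yields a random $\mu\in\M_u^{i+1}$ for which \eqref{eq:pair} holds in expectation. Therefore it holds for some $x$ and $y$. \qed

\section{The exponent is optimal---proof of Theorem \ref{thm:lower}}\label{sec:lower}

The notation of the previous sections is no longer in use. The proof is a dichotomy: either a suitably conditioned gaussian vector has concentrated distances, or $X$ has a large quotient that is close to a cube. We first deal with the cube. The argument combines a stabilization in the spirit of James \cite{James} with the Sauer-Shelah Lemma.

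\begin{Lemma}\label{lem:cube}
There are absolute constants $c,C>0$ such that the following holds. Let $0<\eps<1$ and $K\geq1$, and let $\|\cdot\|_0$ be a norm on $\R^v$ with $\|w\|_\infty\leq\|w\|_0\leq K\|w\|_\infty$. Then its unit ball contains $\lfloor\exp(cvK^{-C/\eps})\rfloor$ points whose mutual distances are at least $2-\eps$.
\end{Lemma}

\begin{proof}
For a nonempty $I\subset[v]$, let $U(I)\in[1,K]$ be the maximum of $\|\cdot\|_0$ on $[-1,1]^I$. Starting from $[v]$, replace $I$ by $J\subset I$ whenever $|J|\geq|I|/16$ and $U(J)<(1-\eps/4)U(I)$. The process stops at a set $I$ of cardinality $m\geq vK^{-C/\eps}$. Write $U=U(I)$.

Let $J\subset I$ with $|J|\geq m/16$. There is a functional $\phi$ of norm one for which $\sum_{l\in J}|\phi_l|\geq(1-\eps/4)U$. Since $\sum_{l\in I}|\phi_l|\leq U$, every $w\in[-1,1]^I$ that agrees on $J$ with the signs of $\phi$ satisfies
\begin{equation}\label{eq:long}
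\|w\|_0\geq(1-\eps/2)U.
\end{equation}

Let $\xi,\xi'$ be independent and uniform in $\{-1,1\}^I$, and put $w=(\xi-\xi')/2$. With probability at least $1-e^{-m/8}$, the support $I'$ of $w$ has at least $m/4$ elements. Given $I'$, the vector $w$ is uniform in $\{-1,1\}^{I'}$. By the previous paragraph, the sign vectors on $I'$ that violate \eqref{eq:long} do not shatter any set of cardinality at least $m/16$. As $m/16\leq|I'|/4$, the Sauer-Shelah Lemma and Hoeffding's inequality show that their proportion is at most $e^{-|I'|/8}$.

Hence \eqref{eq:long} fails with probability at most $2e^{-m/32}$. By the union bound, $\lfloor e^{cm}\rfloor$ independent copies of $\xi/U$ have the required property with positive probability.
\end{proof}

The cube will be supplied by a theorem of Rudelson and Vershynin. A class $\mathcal F$ of functions on $\Omega$ is said to \emph{$t$-shatter} $J\subset\Omega$ if there are numbers $(h_\omega)_{\omega\in J}$ such that for every $\sigma\in\{-1,1\}^J$, some $f\in\mathcal F$ satisfies $\sigma_\omega(f(\omega)-h_\omega)\geq t$ for all $\omega\in J$. We need the following consequence of \cite[Theorem 4.4]{RV}.

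\begin{Theorem}\label{thm:RV}
For $0<\alpha<1$ there is $c(\alpha)>0$ such that the following holds. Let $\mathcal F$ be a class of functions from a finite set $\Omega$ to $[-1,1]$, and let $0<t<1/2$. If $\mathcal F$ contains $M\geq2$ functions that are $t$-separated in the supremum norm, then it $c(\alpha)t$-shatters a set of cardinality at least $c(\alpha)\log M/\log^{1+\alpha}(e|\Omega|/t)$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $B$ be the unit ball of $X$ and let $B^\circ$ be its polar. Let $G$ be the standard gaussian vector and let $\gamma$ be its law. By the $MM^*$-estimate of Figiel, Tomczak-Jaegermann and Pisier (see \cite{AGM}), we may identify $X$ with $\R^n$ in such a way that
\[
\E\|G\|=1,\qquad\E\|G\|_*\leq Cn\log n.
\]
Urysohn's inequality implies that $\gamma(y+rB)\leq(2\pi)^{-n/2}\mathrm{vol}(rB)\leq(C'r\log n)^n$. Thus, for $r_0=c/\log n$ with a suitable absolute constant $c$,
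\begin{equation}\label{eq:smallball}
\gamma(y+r_0B)\leq e^{-3n}\quad\text{for every }y\in\R^n.
\end{equation}

By Sudakov's inequality, there are $F\subset B^\circ$ with $|F|\leq e^{\sqrt n}$ and a map $\pi\colon B^\circ\to F$ such that $\|\phi-\pi\phi\|_2\leq Cn^{-1/4}$ for every $\phi\in B^\circ$. Put
\[
\|x\|_F=\max_{f\in F}|\inr{f,x}|,\qquad h(x)=\sup_{\phi\in B^\circ}\inr{\phi-\pi\phi,x}.
\]
Then $h$ is $Cn^{-1/4}$-Lipschitz, and $|\|x\|-h(x)|\leq\|x\|_F$. Set $\theta=\eps r_0/12$ and $Q=\{x:\|x\|_F\leq\theta\}$.

\vspace{0.5em}
\noindent\underline{\bf Case 1 --- $\gamma(Q)\geq e^{-2n}$.}
Let $x,y$ be independent, each distributed as $G$ conditioned on $Q$. Then $|\|x-y\|-h(x-y)|\leq2\theta$. By \eqref{eq:smallball}, $\PP(\|x-y\|\leq r_0)\leq e^{-n}$, so a median $m$ of $h(x-y)$ satisfies $m\geq r_0-2\theta$.

Since $Q\times Q$ is convex, the law of $(x,y)$ satisfies the gaussian concentration inequality (see \cite{Ledoux}). Therefore
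\[
\PP\big(|\|x-y\|-m|>3\theta\big)\leq2\exp(-c'\theta^2\sqrt n).
\]
Moreover, $(m+3\theta)/(m-3\theta)\leq1+6\theta/(r_0-5\theta)\leq1+\eps$. By the union bound, $\lfloor\exp(c''\eps^2\sqrt n/\log^2n)\rfloor$ independent points form a $(1+\eps)$-equilateral set with positive probability.

\vspace{0.5em}
\noindent\underline{\bf Case 2 --- $\gamma(Q)<e^{-2n}$.}
By Anderson's inequality, every translate of $Q$ has measure less than $e^{-2n}$, whereas $\gamma(2B)\geq1/2$. Thus $B$ contains at least $e^n$ points that are $\theta/2$-separated with respect to $\|\cdot\|_F$.

View $B$ as a class of functions on $F$, and apply Theorem \ref{thm:RV} with $\alpha=\delta$. It gives $f_1,\dots,f_v\in F$ that are $t$-shattered by $B$, where
\[
t=c_1(\delta)\theta,\qquad v\geq c_2(\delta)n^{(1-\delta)/2}.
\]
Let $\Pi x=(\inr{f_l,x})_{l=1}^v$. Taking half the difference of the points that realize $\sigma$ and $-\sigma$ shows that for every sign vector $\sigma$ there is $x\in B$ with $\sigma_l\inr{f_l,x}\geq t$ for all $l$. By convexity,
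\[
t[-1,1]^v\subset\Pi B\subset[-1,1]^v.
\]

Hence the norm whose unit ball is $\Pi B$ satisfies the assumption of Lemma \ref{lem:cube} with $K=1/t\leq C(\eps,\delta)\log n$. For $n$ sufficiently large, that lemma provides at least $\exp(n^{1/2-\delta})$ points of $\Pi B$ with mutual distances at least $2-\eps$. Choose a preimage in $B$ for each of them. The distances between the preimages lie in $[2-\eps,2]$, and $2/(2-\eps)\leq1+\eps$.
\end{proof}

\end{document}
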